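\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DISC}{\mathrm{DISC}}
\newcommand{\UDISC}{\mathrm{UDISC}}
\newcommand{\MIN}{\mathrm{MIN}}
\newcommand{\CL}{\mathrm{CL}}

\begin{document}

\title[Quasirandomness in sparse hypergraphs]{Quasirandomness in sparse hypergraphs\\ and a question of Gowers and Green}
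\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a dense hypergraph, an upper bound on the number of copies of one suitable test hypergraph determines the number of copies of many others. This breaks down when the density $p$ tends to zero. We show that it is restored, in every uniformity, if the test hypergraph has size polylogarithmic in $1/p$, and that such growth is necessary already for graphs. In particular, upper bounds on the edge distribution alone yield a counting lemma. This extends the Kelley--Meka counting lemma from graphs to all hypergraphs.

We also answer the question of Gowers and Green whether a relative Szemer\'edi theorem follows from the smallness of a Gowers norm. No fixed order suffices: for every $s$ there are sets of Behrend-type density without three-term progressions whose normalised indicator functions are arbitrarily close to $1$ in $U^s$. For a majorant bounded by $K$, on the other hand, order $O(\log\log K)$ suffices, and this is best possible.
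\end{abstract}

\maketitle

\section{Introduction}

A discrete structure is called quasirandom if it behaves, in some prescribed respects, like a random structure of the same density. For graphs, the subject goes back to Thomason~\cite{Th} and to Chung, Graham and Wilson~\cite{CGW}. One of its basic facts is that a single inequality controls all subgraph counts. If $G$ has $n$ vertices and fixed density $p$, and the number of homomorphisms from the four-cycle satisfies
\begin{equation}\label{eq:C4}
\hom(C_4,G)\le(1+o(1))p^4n^4,
\end{equation}
then the edges of $G$ are evenly distributed and every fixed graph $F$ satisfies
\begin{equation}\label{eq:count}
\hom(F,G)=(1+o(1))p^{e(F)}n^{v(F)}.
\end{equation}

For $k$-uniform hypergraphs there are several inequivalent theories of this kind. The strongest is due to Chung and Graham~\cite{CG90} and to Kohayakawa, R\"odl and Skokan~\cite{KRS}. The weakest, which concerns linear hypergraphs, was developed in~\cite{KNRS,CHPS}, and intermediate ones were studied by Lenz and Mubayi~\cite{LM}. Towsner~\cite{To} attached such a theory to every set system $\cQ$ on $[k]$, with a hypergraph $M_\cQ$ in the role of $C_4$. Aigner-Horev, Conlon, H\`an, Person and Schacht~\cite{ACHPS} gave combinatorial proofs of his main equivalences.

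All these results concern constant densities. When $p\to0$, the implication from~\eqref{eq:C4} to~\eqref{eq:count} is false, as Alon's triangle-free pseudorandom graphs~\cite{Al} show; see also~\cite{CG02}. Larger test graphs of fixed size do not help. Disproving conjectures of Bollob\'as and Riordan~\cite{BR}, Sah, Sawhney, Tidor and Zhao~\cite{SSTZ} found graphs that satisfy~\eqref{eq:count} for every triangle-free $F$, but not for the triangle.

For this reason, transference theorems assume the counting statement as a hypothesis. The relative Szemer\'edi theorem of Green and Tao~\cite{GT}, in the form given to it by Conlon, Fox and Zhao~\cite{CFZ}, requires a majorant $\nu\colon\Z_N\to[0,\infty)$ satisfying a \emph{linear forms condition}, which is a list of asymptotics like~\eqref{eq:count}. We refer to~\cite{Co} for a survey. Gowers~\cite{Go10} and Green asked whether, for progressions of length $k$, this list can be replaced by the single condition
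\begin{equation}\label{eq:GG}
\|\nu-1\|_{U^s}=o(1)\qquad\text{for some } s=s(k);
\end{equation}
see the concluding remarks of~\cite{CFZ}. It was not even known whether~\eqref{eq:GG} forces one progression in the support of $\nu$. Bennett and Bohman~\cite{BB} showed that $s$ would have to grow with $k$ and that $s=2$ does not work for $k=3$. In the other direction, the much stronger condition $\|\nu-1\|_{U^{k-1}}=o(\|\nu\|_\infty^{-(k-1)})$ is known to suffice~\cite{CFZnote}.

For graphs, a new approach came out of the work of Kelley and Meka~\cite{KM} on Roth's theorem. Kelley, Lovett and Meka~\cite{KLM} showed that triangles can be counted in a sparse graph from \emph{upper} bounds on its density in rectangles of quasipolynomially small measure, together with a degree condition. Filmus, Hatami, Hosseini and Kelman~\cite{FHHK} extended this to arbitrary graphs $F$. These proofs turn a deficit into an excess by using the non-negativity of the odd moments of a positive semidefinite kernel, a step with no evident counterpart for hypergraphs.

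We replace that step by an elementary identity that is insensitive to the uniformity. The outcome is that an upper bound on the count of a version of $M_\cQ$ of size polylogarithmic in $1/p$ gives a counting lemma, for every $k$ and every $\cQ$. We then answer the question of Gowers and Green in the negative, and determine how fast $s$ has to grow for the answer to become positive.

\section{Definitions and the main result}

\subsection{Quasirandom properties for sparse hypergraphs}
Let $H=(V,E)$ be a $k$-uniform hypergraph with $n$ vertices and at least one edge, and let $\vec E\subseteq V^k$ be the set of all orderings of its edges. The \emph{density} of $H$ is $p=|\vec E|/n^k$, and we put $\nu_H=p^{-1}\one_{\vec E}$. Throughout, $\cQ$ is a non-empty family of proper subsets of $[k]$, and logarithms are natural unless a base is shown. For a sequence $\cG=(G_Q)_{Q\in\cQ}$ with $G_Q\subseteq V^Q$, let
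\[
\cK(\cG)=\{x\in V^k\colon (x_i)_{i\in Q}\in G_Q\text{ for all }Q\in\cQ\}.
\]
The first two properties compare $H$ with these sets. The second is one-sided, but may be imposed on very small sets.

\begin{definition}[$\DISC_\cQ$ and $\UDISC_\cQ$]
We say that $H$ satisfies $\DISC_\cQ(\eps)$ if
\[
\big||\vec E\cap\cK(\cG)|-p|\cK(\cG)|\big|\le\eps pn^k\qquad\text{for every }\cG.
\]
It satisfies $\UDISC_\cQ(\delta,\eta)$ if
\[
|\vec E\cap\cK(\cG)|\le(1+\delta)p|\cK(\cG)|\qquad\text{whenever }|\cK(\cG)|\ge\eta n^k.
\]
\end{definition}

Next we describe the hypergraphs to be counted.

\begin{definition}[strongly $\cQ$-simple]
A $k$-uniform hypergraph $F$ is \emph{strongly $\cQ$-simple} if each edge has an ordering $(x_1,\dots,x_k)$ such that, for every other edge $e$, the set $\{i\colon x_i\in e\}$ lies in a member of $\cQ$.
\end{definition}

For $\cQ=\binom{[k]}{j}$, this says that any two edges share at most $j$ vertices, and it agrees with the notion of a $\cQ$-simple hypergraph in~\cite{ACHPS}. Thus $j=1$ gives the linear hypergraphs and $j=k-1$ gives all $k$-uniform hypergraphs. For other families $\cQ$, our notion may be more restrictive, since in~\cite{ACHPS} each edge is compared only with the edges preceding it in some ordering.

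\begin{definition}[$\CL$]
We say that $H$ satisfies $\CL(F,\eps)$ if
\[
\big|\hom(F,H)-p^{e(F)}n^{v(F)}\big|\le\eps p^{e(F)}n^{v(F)}.
\]
\end{definition}

At most $v(F)^2n^{v(F)-1}$ homomorphisms fail to be injective, so one may equally count labelled copies when $p^{e(F)}n\to\infty$.

Finally, we define the test hypergraphs. For an integer $t\ge1$, the vertices of $M_\cQ[t]$ are the pairs $(i,\xi)$ with $i\in[k]$ and $\xi\in[t]^{\cQ_i}$, where $\cQ_i=\{Q\in\cQ\colon i\notin Q\}$. Each $\omega\in[t]^\cQ$ gives the edge $\{(i,\omega|_{\cQ_i})\colon i\in[k]\}$. Then $M_\cQ[2]=M_\cQ$, and $M_\cQ[2^r]$ is obtained by performing each doubling operation of~\cite{ACHPS} $r$ times. For $\cQ=\binom{[k]}{k-1}$, we get the complete $k$-partite hypergraph with classes of size $t$. Two edges $\omega,\omega'$ with $\omega_Q\ne\omega'_Q$ can only meet in classes indexed by $Q$, so $M_\cQ[t]$ is strongly $\cQ$-simple.

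\begin{definition}[$\MIN_\cQ$]
We say that $H$ satisfies $\MIN_\cQ(t,\delta)$ if $M=M_\cQ[t]$ satisfies
\[
\hom(M,H)\le\big((1+\delta)p\big)^{e(M)}n^{v(M)}.
\]
\end{definition}

Note that this allows a factor $1+\delta$ for \emph{each edge} of $M$.

\subsection{Main results}
Our main theorem gives the chain
\begin{equation}\label{eq:chain}
\UDISC_\cQ\Longrightarrow\MIN_\cQ\Longrightarrow\CL\Longrightarrow\DISC_\cQ
\end{equation}
with multiplicative errors that do not depend on $p$. Its substance is the middle implication.

\begin{theorem}[Main result]\label{thm:main}
Let $k\ge2$, let $H$ be a $k$-uniform hypergraph of density $p$, and put $L=\log(e/p)$. Let $t\ge1$ be an integer and $\delta>0$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $H$ satisfies $\UDISC_\cQ(\delta,\delta p^{t^{|\cQ|}})$, then it satisfies $\MIN_\cQ(t,2\delta)$.
\item Let $F$ be strongly $\cQ$-simple with $m\ge1$ edges, and suppose that $\delta\le1/(2m)$ and $t\ge(4L/\delta)^{m-1}$. If $H$ satisfies $\MIN_\cQ(t,\delta)$, then it satisfies $\CL(F,12^m\delta)$.
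\item If $H$ satisfies $\CL(F,\delta)$ for all $F\subseteq M_\cQ$, then it satisfies $\DISC_\cQ(2\delta^{1/2^{|\cQ|}})$.
\end{enumerate}
\end{theorem}

For example, by (i) and (ii), if $H$ admits no homomorphism from $F$, then its density is at least $(1+c)p$ on some set $\cK(\cG)$ of measure at least $\exp(-CL^C)$. Here $c,C>0$ depend only on $F$ and $\cQ$. Part (ii) with $\cQ=\binom{[k]}{k-1}$ also reduces the linear forms condition in the sparse hypergraph removal lemma of~\cite{CFZ} to a single upper bound.

We do not claim the converses in~\eqref{eq:chain}. Moreover, if $\cQ$ covers $[k]$, then $\MIN_\cQ(t,\delta)$ forces $n^k\ge((1+\delta)p)^{-t}$. Hence, like the results of~\cite{KLM,FHHK}, the theorem concerns densities down to $\exp(-(\log n)^{c})$.

We turn to arithmetic progressions. For $f\colon\Z_N\to\R$, the Gowers norm~\cite{Go01} is given by
\[
\|f\|_{U^s}^{2^s}=\E_{x\in\Z_N,\,h\in\Z_N^s}\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h),
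\]
and we write $\mathrm{AP}_k(f)=\E_{x,d}\,f(x)f(x+d)\cdots f(x+(k-1)d)$. The next theorem shows that~\eqref{eq:GG} does not force a single progression, whatever the value of $s$.

\begin{theorem}\label{thm:free}
For all $s\ge1$ and $\eps>0$ there is $C$ such that, for every sufficiently large prime $N$, some set $S\subseteq\Z_N$ of density $\alpha\ge\exp(-C\sqrt{\log N})$ contains no non-trivial three-term arithmetic progression and satisfies
\[
\big\|\alpha^{-1}\one_S-1\big\|_{U^s}\le\eps.
\]
\end{theorem}

If $s$ grows very slowly with the sparseness, the answer changes, even under a one-sided hypothesis that is weaker than $\|\nu-1\|_{U^s}=o(1)$.

\begin{theorem}\label{thm:relative}
For every $k\ge3$ there is $C_k$, and for every $\gamma>0$ there is $c=c(k,\gamma)>0$, such that the following holds. Let $N\to\infty$ through primes, let $K=K(N)\to\infty$, and let $\nu\colon\Z_N\to[0,K]$ satisfy
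\[
\E\nu\ge1-o(1)\quad\text{and}\quad\|\nu\|_{U^s}\le1+o(1)\quad\text{for some }s\ge C_k\log\log K.
\]
Then, for large $N$, every $f$ with $0\le f\le\nu$ and $\E f\ge\gamma$ satisfies $\mathrm{AP}_k(f)\ge c$.
\end{theorem}

The order $\log\log K$ here, and the polylogarithmic size of $t$ in Theorem~\ref{thm:main}, cannot be improved.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}[label=\upshape(\roman*)]
\item There is a sequence of primes $N\to\infty$ and functions $\nu\colon\Z_N\to[0,K]$, with $K\to\infty$ and $\E\nu=1$, such that $\|\nu-1\|_{U^s}\to0$ for some $s\ge\frac1{30}\log\log K$, while $\mathrm{AP}_k(\nu)\to0$ for every fixed $k\ge3$.
\item For $\cQ=\{\{1\},\{2\}\}$, there is a sequence of graphs of density $p\to0$ that satisfy $\MIN_\cQ(t,o(1))$ for some $t\ge(\log(1/p))^{1/100}$, but have $o(p^3n^3)$ triangles.
\end{enumerate}
\end{proposition}

Theorems~\ref{thm:main} and~\ref{thm:relative} are proved in Section~\ref{sec:implications}. The constructions for Proposition~\ref{prop:sharp} and Theorem~\ref{thm:free} are given in Section~\ref{sec:constructions}.

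\section{Implications between quasirandom properties}\label{sec:implications}

\subsection{Two consequences of H\"older's inequality}
Let $U$ be a finite set, and let $X_v$, for $v\in U$, be finite non-empty sets with the uniform measure. For $e\subseteq U$ put $X_e=\prod_{v\in e}X_v$. We regard functions on $X_e$ as functions on $X_U$.

Let $\cT=(T_1,\dots,T_\ell)$ be a list of subsets of $U$, possibly empty or with repetitions, and let $t\ge1$. Put $J_v=\{j\colon v\notin T_j\}$. Choose $x_{v,\xi}\in X_v$ uniformly and independently for all $v\in U$ and $\xi\in[t]^{J_v}$, and call these the \emph{variables of class $v$}. For $\omega\in[t]^\ell$ let $x^\omega=(x_{v,\omega|_{J_v}})_{v\in U}$. For $g\colon X_U\to\R$ define
\[
\Lambda_{\cT,t}(g)=\E\prod_{\omega\in[t]^\ell}g(x^\omega)
\qquad\text{and}\qquad
\|g\|_{\cT,t}=|\Lambda_{\cT,t}(g)|^{1/t^\ell}.
\]
The order of the list is irrelevant. If $g$ is a function on $X_e$, only the sets $T_j\cap e$ matter. In this notation, $\MIN_\cQ(t,\delta)$ says that $\|\nu_H\|_{\cQ,t}\le1+\delta$.

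We use the following fact repeatedly. Given the variables whose class lies in $T_j$, the $t$ families $(x^\omega\colon\omega_j=i)$, for $i\in[t]$, are independent and identically distributed. Each of them is a copy of the family defined by the list with $T_j$ omitted.

The first lemma is a standard property of such norms; compare~\cite{Ha,CL}.

\begin{lemma}\label{lem:holder}
Let $g$ and $g_\omega$, for $\omega\in[t]^\ell$, be non-negative functions on $X_U$.
\begin{enumerate}[label=\upshape(\alph*)]
\item $\E\prod_\omega g_\omega(x^\omega)\le\prod_\omega\|g_\omega\|_{\cT,t}$.
\item If $\cS$ is a sublist of $\cT$, then $\|g\|_{\cS,t}\le\|g\|_{\cT,t}$.
\item If every member of $\cS=(S_1,\dots,S_h)$ lies in a member of $\cT$, and $\tau^h\le t$, then $\|g\|_{\cS,\tau}\le\|g\|_{\cT,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$, and let $Y_i$ be the conditional expectation of $\prod_{\omega_j=i}g_\omega(x^\omega)$ given the variables with class in $T_j$. The left-hand side of (a) equals $\E\prod_iY_i\le\prod_i(\E Y_i^t)^{1/t}$. Moreover, $\E Y_i^t$ is an expression of the original form, with each $g_\omega$ replaced by $g_{\omega'}$, where $\omega'$ is obtained from $\omega$ by setting the $j$th entry to $i$. Doing this for $j=1,\dots,\ell$ in turn proves (a).

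Part (b) follows by taking $g_\omega=g$ if $\omega_j=1$ for all omitted $j$, and $g_\omega=1$ otherwise.

For (c), note that $\Lambda_{\cS,\tau}(g)$ is the $\tau$th moment of a conditional expectation given the variables with class in $S_i$. By Jensen's inequality, it does not decrease when $S_i$ is enlarged. We may therefore assume that $S_i=T_{\pi(i)}$ for some map $\pi\colon[h]\to[\ell]$. Identifying $[\tau]^{\pi^{-1}(j)}$ with a subset of $[t]$ for each $j$ turns $[\tau]^h$ into a sub-box of $[t]^\ell$. Now apply (a) with $g$ on this sub-box and $1$ elsewhere.
\end{proof}

The second lemma removes large weights at a cost of $K^{1/t}$ each. It is an iterated form of the H\"older step of Kelley and Meka~\cite{KM}, and related inequalities for box norms appear in~\cite{DKK}. It is essential that $g$ may take negative values.

\begin{lemma}\label{lem:drop}
Let $t$ be even and $D,K\ge1$. For $j\in[\ell]$, let $h_j\colon X_{T_j}\to[0,K]$ satisfy $\|h_j\|_{(T_1,\dots,T_{j-1}),t}\le D$. Then every $g\colon X_U\to\R$ satisfies
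\[
|\E\, gh_1\cdots h_\ell|\le(DK^{1/t})^\ell\,\|g\|_{\cT,t}.
\]
\end{lemma}

\begin{proof}
Put $g_j=gh_{j+1}\cdots h_\ell$ and $A_j=\Lambda_{(T_1,\dots,T_j),t}(g_j)$ for $0\le j\le\ell$. Fix $j\ge1$ and consider the variables defined by $(T_1,\dots,T_{j-1})$. The product $\Psi=\prod_\omega h_j(x^\omega)$ depends only on those with class in $T_j$. Let $Y$ be the conditional expectation of $\prod_\omega g_j(x^\omega)$ given these variables. Then $A_{j-1}=\E\Psi Y$ and $A_j=\E Y^t=\E|Y|^t$. H\"older's inequality gives
\[
|A_{j-1}|\le\|\Psi\|_\infty^{1/t}(\E\Psi)^{1-1/t}A_j^{1/t}\le(DK^{1/t})^{t^{j-1}}A_j^{1/t}.
\]
Thus $|A_{j-1}|^{1/t^{j-1}}\le DK^{1/t}A_j^{1/t^j}$, and the lemma follows by applying this for $j=1,\dots,\ell$.
\end{proof}

\subsection{$\UDISC_\cQ\Longrightarrow\MIN_\cQ$}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Put $K=1/p$ and $\eta=\delta p^{t^{|\cQ|}}$. For every $\cG$ we have $\E\nu_H\one_{\cK(\cG)}\le(1+\delta)\E\one_{\cK(\cG)}+K\eta$. A function with values in $[0,1]$ is an average of indicator functions. Hence
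\begin{equation}\label{eq:weights}
\E\nu_HW\le(1+\delta)\E W+K\eta
\end{equation}
for every product $W=\prod_Qw_Q$ of functions $w_Q\colon V^Q\to[0,1]$.

Enumerate $[t]^\cQ$ as $\omega^1,\omega^2,\dots$ and let $N_i=\E\prod_{a\le i}\nu_H(x^{\omega^a})$. Fix all variables except those occurring in $x^{\omega^{i+1}}$. For $a\le i$, there is $Q$ with $\omega^a_Q\ne\omega^{i+1}_Q$, and then $\nu_H(x^{\omega^a})$ depends only on the coordinates of $x^{\omega^{i+1}}$ indexed by $Q$. So the product of the first $i$ factors has the form $K^iW$. By~\eqref{eq:weights},
\[
N_{i+1}\le(1+\delta)N_i+K^{i+1}\eta\le(1+\delta)N_i+\delta.
\]
Since $N_0=1$, induction gives $N_i\le(1+2\delta)^i$ for all $i\le t^{|\cQ|}$.
\end{proof}

\subsection{$\MIN_\cQ\Longrightarrow\CL$}
We have to derive a lower bound from upper bounds. For real $y$ and $z$, consider the vectors
\[
u(y)=\tfrac12\big(\sqrt3,\,y\big)\qquad\text{and}\qquad w(z)=\tfrac14\big(\sqrt3(1+z),\,3-z\big).
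\]
Thus $w(z)$ is the reflection of $u(z)$ in the line spanned by $u(1)$. A direct calculation gives
\begin{equation}\label{eq:identity}
\langle u(y),u(y')\rangle=\langle w(y),w(y')\rangle=\frac{3+yy'}4,
\qquad
\langle u(y),w(z)\rangle=\frac{3+3y+3z-yz}8.
\end{equation}
Both expressions equal $1$ when all arguments are $1$. The first has non-negative coefficients, while the second contains $yz$ with a negative sign. The Cauchy--Schwarz inequality bounds the second in terms of the first.

\begin{lemma}\label{lem:reflect}
Let $t\ge2$, let $f\colon X_e\to[0,\infty)$ and $f'\colon X_{e'}\to[0,\infty)$, and put $\varphi=(3+3f+3f'-ff')/8$. If $\|f\|_{(\cT,e'),t}\le1+\delta$ and $\|f'\|_{(\cT,e),t}\le1+\delta$, where $\delta\ge0$, then $\|\varphi\|_{\cT,t}\le(1+\delta)^2$.
\end{lemma}

\begin{proof}
Consider the random tensors
\[
A=\bigotimes_{\omega\in[t]^\ell}u\big(f(x^\omega)\big)\qquad\text{and}\qquad B=\bigotimes_{\omega\in[t]^\ell}w\big(f'(x^\omega)\big).
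\]
By~\eqref{eq:identity}, $\Lambda_{\cT,t}(\varphi)=\E\langle A,B\rangle$. Given the variables with class in $e\cap e'$, the tensors $A$ and $B$ are independent. Writing $\bar A$ and $\bar B$ for their conditional expectations, we obtain
\begin{equation}\label{eq:CS}
|\Lambda_{\cT,t}(\varphi)|=|\E\langle\bar A,\bar B\rangle|\le\big(\E|\bar A|^2\big)^{1/2}\big(\E|\bar B|^2\big)^{1/2}.
\end{equation}
Let $\tilde x$ be obtained from $x$ by resampling all variables whose class is not in $e'$. By~\eqref{eq:identity} again,
\[
\E|\bar A|^2=\E\prod_\omega\frac{3+f(x^\omega)f(\tilde x^\omega)}4
=\sum_{\Omega\subseteq[t]^\ell}\frac{3^{t^\ell-|\Omega|}}{4^{t^\ell}}\,\E\prod_{\omega\in\Omega}f(x^\omega)f(\tilde x^\omega).
\]
The points $x^\omega$ and $\tilde x^\omega$ have the same joint distribution as the points indexed by $(\omega,1)$ and $(\omega,2)$ for the list $(\cT,e')$. By Lemma~\ref{lem:holder}(a), the last expectation is at most $(1+\delta)^{2|\Omega|}$. Hence $\E|\bar A|^2\le(1+\delta)^{2t^\ell}$. The same bound holds for $\bar B$, and~\eqref{eq:CS} completes the proof.
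\end{proof}

We can now prove the counting lemma. It is stated for weighted and not necessarily uniform hypergraphs.

\begin{theorem}\label{thm:weighted}
Let $e_1,\dots,e_m\subseteq U$, let $0<\delta\le1/(2m)$ and $K\ge1$, and let $t$ be even with $K^{1/t}\le1+\delta$. Suppose that the functions $f_i\colon X_{e_i}\to[0,K]$ satisfy
\[
\E f_i\ge1-\delta\qquad\text{and}\qquad\|f_i\|_{(e_j)_{j\ne i},\,t}\le1+\delta
\]
for all $i\in[m]$. Then $|\E f_1\cdots f_m-1|\le12^m\delta$.
\end{theorem}

\begin{proof}
For $I\subseteq[m]$ let $P(I)=\E\prod_{i\in I}f_i$, and put $\rho=(1+\delta)^2$. For $j\le m$ we have $\rho^j\le\exp(2j\delta)\le1+4j\delta$. By Lemma~\ref{lem:holder}(b), the assumed bound on $f_i$ holds for every sublist as well. So Lemma~\ref{lem:drop} applies with $D=1+\delta$ whenever the weights $h_j$ are some of the $f_i$, and each weight costs a factor of at most $\rho$. Taking $g=f_1$ gives
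\[
P([m])\le\rho^m\le1+4m\delta,
\]
which is the required upper bound.

We prove $P(I)\ge1-12^{j}\delta$ by induction on $j=|I|$. This is clear for $j\le1$. For $j\ge2$, pick distinct $a,b\in I$. Apply Lemma~\ref{lem:drop} with $g=(3+3f_a+3f_b-f_af_b)/8$ and with the weights $f_i$, $i\in I\setminus\{a,b\}$. By Lemma~\ref{lem:reflect}, the norm of $g$ is at most $\rho$, so
\[
3P(I\setminus\{a,b\})+3P(I\setminus\{a\})+3P(I\setminus\{b\})-P(I)\le8\rho^{j-1}\le8+32j\delta.
\]
By the induction hypothesis,
\[
P(I)\ge1-\big(3\cdot12^{j-2}+6\cdot12^{j-1}+32j\big)\delta\ge1-12^j\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $e_1,\dots,e_m$ be the edges of $F$. Take $U=V(F)$ and $X_v=V$, and let $f_i$ be the symmetric function $\nu_H$, viewed as a function on $X_{e_i}$. Then $\E f_i=1$ and
\[
\E f_1\cdots f_m=\frac{\hom(F,H)}{p^mn^{v(F)}}.
\]
Put $K=1/p$ and $\tau=2\lceil L/\delta\rceil\le4L/\delta$, so that $K^{1/\tau}\le\exp(\delta/2)\le1+\delta$. Identify $e_i$ with $[k]$ using the ordering given by strong $\cQ$-simplicity. Each of the $m-1$ sets $e_j\cap e_i$ with $j\ne i$ then lies in a member of $\cQ$. Since $\tau^{m-1}\le t$, Lemma~\ref{lem:holder}(c) gives
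\[
\|f_i\|_{(e_j)_{j\ne i},\,\tau}\le\|\nu_H\|_{\cQ,t}\le1+\delta.
\]
Theorem~\ref{thm:weighted}, with $\tau$ in place of $t$, finishes the proof.
\end{proof}

\subsection{$\CL\Longrightarrow\DISC_\cQ$}
Here the argument for dense hypergraphs from~\cite{ACHPS} carries over.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $m=2^{|\cQ|}$. Expanding the product gives
\[
\Lambda_{\cQ,2}(\nu_H-1)=\sum_F(-1)^{m-e(F)}\frac{\hom(F,H)}{p^{e(F)}n^{v(F)}},
\]
where $F$ ranges over the $2^m$ spanning subhypergraphs of $M_\cQ$. The signs sum to zero, so the right-hand side has absolute value at most $2^m\delta$. Lemma~\ref{lem:drop} with $t=2$, $D=K=1$ and the weights $\one_{G_Q}$ now gives
\[
|\E(\nu_H-1)\one_{\cK(\cG)}|\le\|\nu_H-1\|_{\cQ,2}\le2\delta^{1/m}.\qedhere
\]
\end{proof}

\subsection{From Gowers norms to linear forms}
Throughout this subsection, $N$ is prime. Recall from~\cite{Go01} that $\|f\|_{U^s}$ is non-decreasing in $s$. Recall also the Gowers--Cauchy--Schwarz inequality, which states that $|\E_{y,h}\prod_\omega f_\omega(y+\omega\cdot h)|\le\prod_\omega\|f_\omega\|_{U^s}$.

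\begin{lemma}\label{lem:gowers}
Let $\nu\colon\Z_N\to\R$, and define $f(x)=\nu(\sum_{v\in e}c_vx_v)$ on $\Z_N^e$, where all $c_v$ are non-zero. If $\cT$ is a list of $\ell\ge1$ proper subsets of $e$ and $r\ge1$, then $\|f\|_{\cT,2^r}\le\|\nu\|_{U^{r\ell}}$.
\end{lemma}

\begin{proof}
Replacing $2^r$ by $2$ and repeating each member of $\cT$ $r$ times does not change the left-hand side. So we may assume that $r=1$, and we index the points $x^\omega$ by $\omega\in\{0,1\}^\ell$. Choose $v_0\in e$ and, for each $j\in[\ell]$, some $v_j\in e\setminus T_j$. For $y,h_1,\dots,h_\ell\in\Z_N$, add $c_{v_0}^{-1}y$ to every variable of class $v_0$. For each $j\in[\ell]$, also add $c_{v_j}^{-1}\xi_jh_j$ to every variable $x_{v_j,\xi}$. This preserves the distribution of the variables, and it adds $y+\omega\cdot h$ to the argument of $\nu$ in $f(x^\omega)$. Now average over $y$ and $h$ for fixed $x$, and apply the Gowers--Cauchy--Schwarz inequality to the resulting translates of $\nu$.
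\end{proof}

\begin{lemma}\label{lem:forms}
Let $m\ge2$, and let $\psi_1,\dots,\psi_m\colon\Z_N^d\to\Z_N$ be pairwise linearly independent linear forms. Let $0<\delta\le1/(2m)$, $K\ge1$ and $L=\log(eK)$. If $\nu\colon\Z_N\to[0,K]$ satisfies $\E\nu\ge1-\delta$ and $\|\nu\|_{U^s}\le1+\delta$ for some $s\ge(m-1)\lceil\log_2(2L/\delta)\rceil$, then
\[
\Big|\E_x\prod_{i=1}^m\nu(\psi_i(x))-1\Big|\le12^m\delta.
\]
\end{lemma}

\begin{proof}
For each ordered pair $i\ne j$, choose $z_{ij}\in\Z_N^d$ with $\psi_j(z_{ij})=0\ne\psi_i(z_{ij})$. Replacing $x$ by $x+\sum_{i\ne j}y_{ij}z_{ij}$, with new uniform variables $y_{ij}$, does not change the average. Let $U$ index all variables, old and new. Let $e_i$ be the set of those that have a non-zero coefficient in the $i$th form. Then $y_{ij}$ belongs to $e_i$ but not to $e_j$, so $e_i\cap e_j$ is a proper subset of $e_i$. Let $t=2^r$ with $r=\lceil\log_2(2L/\delta)\rceil$, so that $K^{1/t}\le1+\delta$. By Lemma~\ref{lem:gowers}, the functions $\nu\circ\psi_i$ satisfy the hypotheses of Theorem~\ref{thm:weighted}.
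\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
Consider the $k2^{k-1}$ forms
\[
\sum_{i\in[k]\setminus\{j\}}(i-j)x_i^{(\omega_i)},\qquad j\in[k],\quad\omega\in\{0,1\}^{[k]\setminus\{j\}},
\]
in the $2k$ variables $x_i^{(0)},x_i^{(1)}$. The relative Szemer\'edi theorem of Conlon, Fox and Zhao~\cite{CFZ} states that the desired conclusion holds, with $c=c(k,\gamma)$, provided that $\E\prod_\psi\nu(\psi)=1+o(1)$ for every subset of these forms.

For $N>k$ the forms have distinct non-empty supports, so they are pairwise independent. Let $L=\log(eK)$ and $\delta=\max\{1-\E\nu,\ \|\nu\|_{U^s}-1,\ 1/L\}=o(1)$. Then $\lceil\log_2(2L/\delta)\rceil=O(\log\log K)$. If $C_k$ is large enough, Lemma~\ref{lem:forms} applies to every subset of at least two forms. For a single form we use $1-\delta\le\E\nu\le\|\nu\|_{U^s}\le1+\delta$.
\end{proof}

\section{Distinguishing uniformity from counting}\label{sec:constructions}

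\subsection{Riesz products}
The first construction adapts the idea of~\cite{SSTZ}. One multiplies many small independent perturbations, which affect triangles and progressions at third order, but cubes only at fourth order.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $\lambda\to0$ and put
\[
s=\big\lfloor\tfrac1{16}\log_2(1/\lambda)\big\rfloor,\qquad D=\lfloor\lambda^{-7/2}\rfloor,\qquad M=2^{s+2},\qquad K=\exp(4\lambda^{-5/2}).
\]
Then $s\ge\frac1{30}\log\log K$ for small $\lambda$. For a prime $N>M^{D+1}$ define
\[
\nu(x)=\prod_{i=1}^D\Big(1-2\lambda\cos\frac{2\pi M^ix}N-2\lambda\cos\frac{4\pi M^ix}N\Big).
\]
This function is even and takes values in $[0,K]$.

Let $\psi_1,\dots,\psi_m$ be integer linear forms such that the absolute values of the coefficients of each variable sum to less than $M/2$. A sum $\sum_{i=1}^D b_iM^i$ with integers $|b_i|<M$ is divisible by $N$ only if all $b_i$ vanish. Expanding into characters therefore gives
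\begin{equation}\label{eq:riesz}
\E\prod_{a=1}^m\nu(\psi_a)=\sum_r(-\lambda)^{|r|}.
\end{equation}
Here $r=(r_{a,i})$ ranges over the $m\times D$ arrays with entries in $\{0,\pm1,\pm2\}$ such that $\sum_ar_{a,i}\psi_a=0$ for every $i$, and $|r|$ is the number of non-zero entries. In particular, $\E\nu=1$.

For the forms of a $k$-term progression, every non-zero column has at least three non-zero entries, and $\pm(1,-2,1,0,\dots,0)$ are admissible columns. Hence
\[
\mathrm{AP}_k(\nu)\le\big(1-2\lambda^3+O_k(\lambda^4)\big)^D\to0.
\]

For the $2^s$ forms $x+\omega\cdot h$, any three are linearly independent, so every non-zero column has at least four non-zero entries. Replacing $\nu$ by $\nu-1$ in~\eqref{eq:riesz} restricts the sum to arrays without a zero row, and these have $|r|\ge2^s$. Put $z=\lambda^{-1/8}2^{-s-2}$, which is at least $1$ for small $\lambda$. Then
\[
\|\nu-1\|_{U^s}^{2^s}\le z^{-2^s}\sum_r(\lambda z)^{|r|}\le z^{-2^s}\Big(1+\sum_{j\ge4}(4\cdot2^s\lambda z)^j\Big)^D\le z^{-2^s}(1+2\lambda^{7/2})^D\le e^2z^{-2^s}.
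\]
Thus $\|\nu-1\|_{U^s}\le e/z\le11\lambda^{1/16}$, which proves (i).

For (ii), let $f(x,y)=\nu(x-y)$ and $t=2^{\lfloor s/2\rfloor}\ge\lambda^{-1/32}/2$. Lemma~\ref{lem:gowers} gives $\|f\|_{\cQ,t}\le1+11\lambda^{1/16}$. By~\eqref{eq:riesz},
\[
\E f(x,y)f(y,z)f(z,x)=(1-4\lambda^3)^D\to0.
\]
Form a random graph on $\Z_N$ by joining distinct $x$ and $y$ independently with probability $f(x,y)/K$. Fix $\lambda$ and let $N\to\infty$. By the bounded differences inequality, with high probability the homomorphism density of each $F\in\{K_2,K_3,K_{t,t}\}$ is within $o(1)$ of $K^{-e(F)}$ times the corresponding average of $f$. For large $N$ we obtain a graph of density $p=(1+o(1))/K$ that satisfies $\MIN_\cQ(t,12\lambda^{1/16})$ and has at most $(1-4\lambda^3)^Dp^3N^3$ triangles. Finally, $t\ge(\log(1/p))^{1/100}$ for small $\lambda$.
\end{proof}

\subsection{Uniform sets without progressions}
Let $N$ be a large prime and fix $m\ge1$. Call $X\subseteq\Z_N$ \emph{generic} if $|X|\le m$ and $X$ contains no non-trivial three-term progression. A \emph{labelled set} is a subset of $\Z_N$ with a label on each element. We call it \emph{rigid} if, in every three-term progression that it contains, all terms have the same label. For a random labelled set $S$ and a constant $K\ge1$, put
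\[
\mu(X)=K^{|X|}\,\PP(X\subseteq S),\qquad\kappa(X)=K^{|X|}\,\PP(X\subseteq S\text{ and two points of }X\text{ share a label}).
\]
We first construct a rigid set with $\mu\approx1$ and $\kappa\approx0$ on all generic sets. We then split its label classes repeatedly until they are singletons.

\begin{lemma}\label{lem:first}
For all $m\ge1$ and $\zeta>0$ there is $K_0$ such that, for every large prime $N$, there are a random rigid labelled set $S\subseteq\Z_N$ and a constant $K\in[1,K_0]$ with $|\mu(X)-1|\le\zeta$ and $\kappa(X)\le\zeta$ for all generic $X$.
\end{lemma}

\begin{proof}
Implied constants depend only on $m$. Let $B$ be a large integer and let $N$ be large in terms of $B$. Put
\[
w=\lfloor NB^{-1-1/(2m)}\rfloor,\qquad\sigma=(2w+1)/N,\qquad\eta=B\sigma.
\]
Then $\eta=O(B^{-1/(2m)})$, so $\eta\le1$, and $\sigma\eta^{-m}=O(B^{-1/2})$. Write $\|u\|$ for the distance from $u\in\Z_N$ to $0$, and let $P=\{u\colon\|u\|\le w\}$, a set of density $\sigma$.

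Let $\Gamma\subseteq\Z_N$ contain each point independently with probability $q=1/(2w+1)$. Let $A$ consist of all $u$ with $\|u\|>3w$ such that $\Gamma$ has a point within distance $w$ of $u$, but none within distance $3w$ of $-u$. By the triangle inequality,
\begin{equation}\label{eq:anti}
\|u+u'\|>2w\qquad\text{for all }u,u'\in A.
\end{equation}
Call $u_1,\dots,u_r$ \emph{separated} if $\|u_i+u_j\|>6w$ for all $i,j$, and $\|u_i-u_j\|>6w$ for all $i\ne j$. In that case the $2r$ relevant intervals are disjoint. So all the $u_i$ lie in $A$ with probability exactly $a^r$, where
\[
a=\big(1-(1-q)^{2w+1}\big)(1-q)^{6w+1}\ge1/200.
\]

Let $T(x)=bx+c$, with $b,c\in\Z_N$ uniform and independent of each other and of $\Gamma$. Take independent copies $(T_i,A_i)$ of $(T,A)$ for $i\in[B]$. Put $x$ into $S$ with label $j$ if
\[
T_j(x)\in P\qquad\text{and}\qquad T_i(x)\in A_i\quad\text{for all }i\ne j.
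\]
The label is unique because $P\cap A_j=\emptyset$.

To see that $S$ is rigid, let $x,y,z\in S$ satisfy $x+z=2y$, and let $y$ have label $j$. Then $\|T_j(x)+T_j(z)\|\le2w$. By~\eqref{eq:anti}, one of $x$ and $z$, say $x$, has label $j$. It follows that $\|T_j(z)\|\le3w$, so $T_j(z)\notin A_j$ and $z$ has label $j$ too.

Let $K=(B\sigma a^{B-1})^{-1}$, which is at least $1$ and is bounded in terms of $B$. For generic $X$ and $Y\subseteq X$, define
\[
Z(Y)=\sigma^{-|Y|}a^{-|X\setminus Y|}\,\PP\big(T(Y)\subseteq P\text{ and }T(X\setminus Y)\subseteq A\big).
\]
Summing over the possible labellings of $X$ gives
\begin{equation}\label{eq:labels}
\mu(X)=B^{-|X|}\sum_{\chi\colon X\to[B]}\ \prod_{i=1}^BZ\big(\chi^{-1}(i)\big),
\end{equation}
and $\kappa(X)$ is the contribution of the non-injective $\chi$. We claim that
\begin{equation}\label{eq:Z}
Z(Y)=1+O(\sigma)\ \text{ if }|Y|\le1,\qquad Z(Y)=O(\sigma^{2-|Y|})\ \text{ if }|Y|\ge2.
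\end{equation}
The second estimate holds because the images under $T$ of two distinct points are independent and uniform.

For $Y=\emptyset$, all sums $T(x)+T(x')$ with $x,x'\in X$ are uniform, as are all differences $T(x)-T(x')$ with $x\ne x'$. So the points $T(x)$, $x\in X$, are separated with probability $1-O(\sigma)$, which gives the first estimate. For $Y=\{y\}$, condition on the value of $T(y)\in P$; the coefficient $b$ remains uniform. For $x,x'\in X\setminus\{y\}$ we have
\[
T(x)+T(x')=2T(y)+b(x+x'-2y),
\]
and $x+x'-2y\ne0$ because $X$ is generic. Hence these sums are still uniform, and so are the differences. The same argument applies, proving~\eqref{eq:Z}.

By~\eqref{eq:Z}, the injective $\chi$ contribute $(1-O(1/B))(1+O(\sigma))^B=1+O(\eta+1/B)$ to~\eqref{eq:labels}. For $1\le d<m$, there are $O(B^{|X|-d})$ maps $\chi$ whose image has size $|X|-d$. Each has at least one fibre of size two or more, so its product in~\eqref{eq:labels} is $O(\sigma^{1-d})$. The non-injective $\chi$ therefore contribute
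\[
O\Big(\sum_{1\le d<m}B^{-d}\sigma^{1-d}\Big)=O(\sigma\eta^{-m}).
\]
Both errors tend to zero as $B\to\infty$.
\end{proof}

To split the label classes we use independent random copies of a Behrend set. Shmerkin~\cite{Sh} used a similar device to construct Salem sets without progressions. By Behrend's theorem~\cite{Be}, there is a constant $c_0$ such that, for each $M\ge2$, some set $R_M\subseteq[M]$ of size at least $M\exp(-c_0\sqrt{\log M})$ contains no non-trivial three-term progression. Put $\beta_M=\frac1{20}\exp(-c_0\sqrt{\log M})$.

\begin{lemma}\label{lem:split}
Let $2\le M\le N/10$, let $S$ be a random rigid labelled set and let $K\ge1$. Then there are a random rigid labelled set $S'$ and a constant $K'\in[K,K/\beta_M]$ whose associated functions $\mu'$ and $\kappa'$ satisfy
\[
|\mu'(X)-\mu(X)|\le\beta_M^{-m}\kappa(X)\qquad\text{and}\qquad\kappa'(X)\le\frac{m^2\beta_M^{-m}}M\,\kappa(X)
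\]
whenever $|X|\le m$. If $M=\lfloor N/10\rfloor$, then all elements of $S'$ have distinct labels.
\end{lemma}

\begin{proof}
Let $w=\lfloor N/(10M)\rfloor$, and let $W$ be the union of the intervals $I_r=\{4rw+1,\dots,4rw+w\}$ over $r\in R_M$. Its density $\beta$ in $\Z_N$ is at least $\beta_M$. Since $W\subseteq[1,N/2]$, every three-term progression in $W$ is also one in the integers. If its terms lie in $I_{r_1}$, $I_{r_2}$ and $I_{r_3}$, then $4w|r_1+r_3-2r_2|<2w$, and hence $r_1=r_2=r_3$.

For every label $j$ of $S$, choose independently a uniformly random invertible affine map $T_j$ of $\Z_N$. Keep an element $x$ with label $j$ if $T_j(x)\in W$, and give it the new label $(j,r)$, where $T_j(x)\in I_r$. The resulting set $S'$ is rigid. If $M=\lfloor N/10\rfloor$, then $w=1$ and the new labels are distinct. Put $K'=K/\beta$.

Condition on an outcome of $S$ that contains $X$. If the labels on $X$ are distinct, then $X\subseteq S'$ with probability exactly $\beta^{|X|}$. Otherwise, $\beta^{-|X|}$ times this probability lies in $[0,\beta_M^{-m}]$. This proves the first estimate.

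Two distinct points $x$ and $x'$ can share a new label only if they share an old label $j$ and $\|T_j(x)-T_j(x')\|<w$. This difference is uniform among the non-zero residues, so the event has probability at most $2w/N\le1/M$. A union bound over the pairs in $X$ proves the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We may assume that $\eps\le1$. Let $m=2^s$, and fix $M$ so large that $m^2\beta_M^{-m}/M\le1/2$. Put $M^*=\lfloor N/10\rfloor$ and
\[
J=\lceil m\log_2(1/\beta_{M^*})\rceil=O\big(\sqrt{\log N}\big).
\]
Start with the set from Lemma~\ref{lem:first} for a small $\zeta>0$. Apply Lemma~\ref{lem:split} $J$ times with $M$, and then once with $M^*$. The final set $S$ is rigid and its labels are distinct, so it contains no non-trivial three-term progression. The final constant satisfies
\[
K\le K_0\beta_M^{-J}\beta_{M^*}^{-1}=\exp\big(O(\sqrt{\log N})\big).
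\]
For generic $X$, we have $\kappa(X)\le2^{-j}\zeta$ after $j\le J$ steps. Hence, at the end,
\[
|\mu(X)-1|\le\zeta+\sum_{j<J}\beta_M^{-m}2^{-j}\zeta+\beta_{M^*}^{-m}2^{-J}\zeta\le(2+2\beta_M^{-m})\zeta=:\zeta'.
\]

Let $\nu=K\one_S$. Unless $\omega,\omega',\omega''\in\{0,1\}^s$ are all equal, the vector $\omega+\omega''-2\omega'$ is non-zero modulo $N$. So, for all but a fraction $m^3/N$ of the pairs $(x,h)$, the $m$ points $x+\omega\cdot h$ are distinct and form a generic set. For such a pair, expanding the product shows that the expectation of $\prod_\omega(\nu(x+\omega\cdot h)-1)$ over $S$ is at most $2^m\zeta'$. For every other pair, the product is at most $K^m$. Therefore
\[
\E\|\nu-1\|_{U^s}^{m}\le2^m\zeta'+m^3K^m/N\le(\eps/3)^m,
\]
provided that $\zeta$ is small and $N$ is large.

Fix an outcome with $\|\nu-1\|_{U^s}\le\eps/3$, and let $\alpha$ be the density of $S$. The mean of $\nu$ is $K\alpha$, so $|K\alpha-1|\le\eps/3$. In particular, $\alpha\ge1/(2K)$ and
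\[
\big\|\alpha^{-1}\one_S-1\big\|_{U^s}=\frac{\|\nu-K\alpha\|_{U^s}}{K\alpha}\le\frac{2\eps/3}{1-\eps/3}\le\eps.\qedhere
\]
\end{proof}

\end{document}
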